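# Counting Queries over DL-Lite Ontologies with Functional Roles Are Ackermann-Complete

Claude

*Autonomous unpublished manuscript*

## Abstract

Counting conjunctive queries (CCQs) ask for bounds on the number of query matches that are valid in all models of a knowledge base. Their complexity is known for DL-Lite and several of its extensions, but with functional roles even decidability has remained open. We show that CCQ answering is Ackermann-complete for every description logic between DL-Lite$_{\mathcal F}$ and $\mathcal{ALCHOIQ}$, over arbitrary and over finite models, and that the best certain interval is computable. For a fixed ontology and query the problem is primitive recursive, and every primitive recursive language reduces to such a problem. The same constructions show that plain conjunctive query entailment is Ackermann-complete for $\mathcal{ALCHOIQ}$ and undecidable for $\mathcal{SHOIF}$, hence for OWL DL.

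## 1 Introduction

In ontology-mediated query answering, a query is evaluated over all models of a dataset and an ontology. A count usually varies between these models, so Kostylev and Reutter [2015] proposed to return bounds that hold in all of them. Bienvenu, Manière and Thomazo [2020] extended this idea to general counting conjunctive queries (CCQs). Their main theorem bounds the size of countermodels for DL-Lite$_{\mathsf{core}}$ and DL-Lite$_{\mathcal R}$. It gives coNP data complexity, and coNEXP and coN2EXP upper bounds in combined complexity. The combined complexity was later shown to be exactly coNEXP and 2EXP, and the upper bounds were extended to $\mathcal{ELHI}_\bot$ [Bienvenu et al., 2022] and $\mathcal{ALCHI}$ [Manière, 2022].

None of these logics can say that a role is functional. Bienvenu et al. [2020] asked what happens with functional roles and number restrictions, and noted that queries that are both *rooted* and *exhaustive* remain in $\mathsf{TC}^0$ for DL-Lite$_{\mathcal F}$, by work of Cima et al. [2019]. Calvanese et al. [2020] allow at-least restrictions only. Manière and Przybyłko [2025] allow functionality, and their algorithms are for queries with a single atom. To our knowledge, decidability for general CCQs was unknown.

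The difficulty is that a count can simulate nominals, and querying with nominals, inverse roles and functionality is poorly understood even for plain conjunctive queries (CQs). Rudolph and Glimm [2010] proved decidability for $\mathcal{ALCHOIQ}$ without a complexity bound, and left open the case of transitive roles in the query. The best lower bound was coN2EXP [Glimm et al., 2011]. Over finite models, entailment of unions of CQs is undecidable for $\mathcal{SHOIF}$ [Rudolph, 2016], and decidability was known for logics that omit one of the three features [Gogacz et al., 2018].

We make the following contributions.

1. CCQ answering is Ackermann-complete from DL-Lite$_{\mathcal F}$ up to $\mathcal{ALCHOIQ}$, over arbitrary and over finite models.
2. Its data complexity is primitive recursive, and this is optimal. The lower bounds need one functionality axiom and hold for rooted CCQs as well as for exhaustive CCQs.
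3. CQ entailment and finite CQ entailment are Ackermann-complete from $\mathcal{ALCOIF}$ up to $\mathcal{ALCHOIQ}$. One transitive role with two subroles makes both CCQ answering and CQ entailment undecidable.
4. Both ends of the best certain interval are computable for $\mathcal{ALCHOIQ}$.

## 2 Preliminaries

**Syntax and Semantics.** A *role* is an atomic role $P$ or its inverse $P^-$. Concepts of $\mathcal{ALCHOIQ}$ are built from atomic concepts and nominals $\{a\}$ using Boolean connectives and the restrictions ${\geq}n\,R.C$ and ${\leq}n\,R.C$. A TBox $\mathcal T$ consists of axioms $C\sqsubseteq D$, $R\sqsubseteq S$ and $R\sqsubseteq\neg S$. A knowledge base (KB) $\mathcal K=(\mathcal T,\mathcal A)$ also has an ABox of assertions $A(a)$ and $P(a,b)$. We write $\mathsf{funct}(R)$ for $\top\sqsubseteq{\leq}1\,R.\top$.

DL-Lite$_{\mathcal F}$ allows $\mathsf{funct}(R)$ and $B_1\sqsubseteq(\neg)B_2$, where each $B_i$ is atomic or of the form $\exists R$. The logic $\mathcal{ALCOIF}$ has no role inclusions, and counts only through $\exists R.C$ and $\mathsf{funct}(R)$. Its extension $\mathcal{SHOIF}$ has positive role inclusions and transitivity axioms, provided that functional roles have no transitive subroles.

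The semantics is standard. We make the unique names assumption and identify the individuals of the input with their interpretations. By the Löwenheim–Skolem theorem, countable models suffice.

**Complexity Classes.** Let $F_0(t)=t+1$ and $F_{k+1}(t)=F_k^t(t)$, where the exponent denotes iteration. Each $F_k$ is monotone and primitive recursive, and every primitive recursive function is eventually dominated by some $F_k$. The class $\mathsf{Ack}$ consists of the problems decidable in time $F_{g(n)}(g(n))$ for a primitive recursive $g$. Completeness refers to primitive recursive reductions [Schmitz, 2016].

## 3 Counting Queries

Since a candidate answer tuple can be substituted into the query, we omit answer variables.

**Definition 1.** A *CCQ* has the form $q=\exists\mathbf y\exists\mathbf z\,\psi$, where $\psi$ is a conjunction of concept and role atoms over individuals, *existential* variables $\mathbf y$ and *counting* variables $\mathbf z$. A *match* in $\mathcal I$ is a homomorphism from $q$ to $\mathcal I$, and its restriction to $\mathbf z$ is a *c-match*. We write $q^{\mathcal I}\in\mathbb N\cup\{\infty\}$ for the number of c-matches. An interval $[m,M]$ is *certain* if $m\le q^{\mathcal I}\le M$ for all models $\mathcal I$ of $\mathcal K$.

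A CCQ is *exhaustive* if $\mathbf y$ is empty, and *rooted* if each of its connected components contains an individual. A CQ is a CCQ with $\mathbf z$ empty, and it is *entailed* if $[1,\infty]$ is certain.

**Example 1.** Take the assertion $A(a)$ and the axioms $A\sqsubseteq\exists P$, $\exists P^-\sqsubseteq\exists P$, $A\sqsubseteq\neg\exists P^-$, $\mathsf{funct}(P)$ and $\mathsf{funct}(P^-)$. The interval $[1,1]$ is certain for $\exists z\,P(a,z)$, whereas $\exists y\exists z\,P(y,z)$ has infinitely many c-matches in every model. In particular, countermodels cannot always be chosen finite.

*CCQ answering* asks whether a given interval, written in binary, is certain. Its *finite* variant considers finite models only.

**Theorem 1.** *For every logic between DL-Lite$_{\mathcal F}$ and $\mathcal{ALCHOIQ}$, the following hold for CCQ answering and for its finite variant.*

1. *The problem is $\mathsf{Ack}$-complete in combined complexity.*
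2. *For every fixed TBox and CCQ, it is primitive recursive.*
3. *Every primitive recursive language reduces in polynomial time to the problem for some fixed TBox and CCQ.*

*The lower bounds hold for exhaustive CCQs, and also for rooted CCQs.*

| | Data | Combined |
|---|---|---|
| DL-Lite$_{\mathsf{core}}$ | coNP-complete | coNEXP-complete |
| DL-Lite$_{\mathcal R}$ to $\mathcal{ALCHI}$ | coNP-complete | 2EXP-complete |
| DL-Lite$_{\mathcal F}$ to $\mathcal{ALCHOIQ}$ | **primitive recursive (optimal)** | **Ack-complete** |
| DL-Lite$_{\mathcal F}$ with subroles and transitivity | **undecidable** | **undecidable** |

*Table 1: CCQ answering over arbitrary models. New results are in bold.*

Throughout, $s=|\mathcal T|+|q|$. A quantity is *Ackermannian in $x$* if it is at most $F_{g(s)}(g(s+x))$ for a fixed elementary function $g$. Since $F_k(F_k(t))\le F_{k+1}(t)$ for $t\ge2$, such bounds are closed under composition and under elementary functions. For fixed $\mathcal T$ and $q$, they are primitive recursive in $x$.

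## 4 General Counting CQs

The upper bounds rest on the following counterpart of the countermodel theorem of Bienvenu et al. [2020].

**Theorem 2.** *One can decide, in time Ackermannian in $|\mathcal A|+m$, whether an $\mathcal{ALCHOIQ}$ KB has a model with fewer than $m$ c-matches, and whether it has a finite such model. In the latter case, it has one of size Ackermannian in $|\mathcal A|+m$.*

We describe countermodels by finite *blueprints*. The balance equations follow the treatment of invertible edges by Pratt-Hartmann [2005], and the folding step is a form of the coloured blocking of Gogacz et al. [2018]. Replacing elements by more generic ones is a finitary analogue of the limit construction of Rudolph and Glimm [2010]. The main new step is Lemma 4, which bounds the number of elements that cannot be replaced.

### 4.1 Blueprints

We discard assertions whose predicate occurs in neither $\mathcal T$ nor $q$. By naming subconcepts, we may assume that every axiom is a role inclusion (positive or negative), a concept inclusion without roles, an *at-least axiom* $A\sqsubseteq{\ge}n\,R.A'$, or an *at-most axiom* $A\sqsubseteq{\le}n\,R.A'$, with $A,A'$ atomic.

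Let $\mathsf{Ind}$ be the set of individuals of $\mathcal K$ and $q$, which we assume nonempty. Let $\ell$ be the number of terms of $q$, or $2$ if that is larger. Let $d$ be $\ell$ plus the sum of all numbers in $\mathcal T$.

We equip interpretations with partial functions $u\mapsto u\cdot i$ for $1\le i\le d$, called *ports*, and extend this notation to words over $\{1,\dots,d\}$. The *star* of $u$ consists of $u$ and the defined elements $u\cdot i$. An *edge* $u\cdot i=v$ is *two-way* if $v\cdot j=u$ for some $j$, called the *mate* of $i$ at $u$. Otherwise it is *one-way*.

**Definition 2.** A *premodel* is an interpretation with ports, a set of *marked* elements, and a *tag* in $\{1,\dots,d^{\ell+1}\}$ for each element, such that:

- **(P1)** $u,u\cdot1,\dots,u\cdot d$ are pairwise distinct where defined.
- **(P2)** The ABox holds, and so do all axioms except possibly the at-least axioms. For each axiom $A\sqsubseteq{\le}n\,R.A'$ and each $u$ in $A$, the star of $u$ contains all $R$-successors of $u$ in $A'$.
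- **(P3)** Distinct elements joined by a path of at most $\ell$ two-way edges have distinct tags.
- **(P4)** Every element that occurs in a c-match is marked.

An element is *complete* if its star contains witnesses for all at-least axioms that apply to it.

Every model becomes a premodel with only complete elements. This needs at most $d-\ell$ ports per element, and tags can be chosen greedily because the two-way edges form a graph of degree at most $d$. The restriction of a premodel to a superset of $\mathsf{Ind}$ is again a premodel.

The *colour* of $u$ records its atomic concepts, mark and tag, the roles containing $(u,u)$, and its defined ports. For each such port $i$, it also records the roles containing $(u,u\cdot i)$ and the mate of $i$, if any.

Fix a finite set of elements $N\supseteq\mathsf{Ind}$. The *name* of $u$ is $u$ if $u\in N$, and $*$ otherwise. The *view* $\pi_r(u)$ maps each word $w$ of length at most $r$ for which $u\cdot w$ is defined to the colour and name of $u\cdot w$. A view is *named* if its name at the empty word is not $*$. We write $\alpha\trianglelefteq\beta$ if the views $\alpha,\beta$ have the same domain and colours, and each name in $\alpha$ is either $*$ or the name in $\beta$ at the same word. This relation is transitive.

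The *pattern* of $u$ is $p=\pi_{\ell+1}(u)$. It determines $p^\circ=\pi_\ell(u)$ and $p/i=\pi_\ell(u\cdot i)$. Let $E(\alpha,i,\beta,j)$ be the set of patterns $p$ such that $p^\circ=\alpha$, $p/i=\beta$, and $i$ has mate $j$. A multiset $\mu$ of patterns, with multiplicities in $\mathbb N\cup\{\infty\}$, is *balanced* if, for all $\alpha,i,\beta,j$,
$$\mu(E(\alpha,i,\beta,j))=\mu(E(\beta,j,\alpha,i)).$$
The multiset of the patterns of all elements of a premodel is balanced, as witnessed by the bijections $u\mapsto u\cdot i$.

**Definition 3.** A *blueprint* $(\mathcal B,N,\mu_0,\mu_1)$ consists of a finite premodel $\mathcal B$, a set $N\supseteq\mathsf{Ind}$ of its elements, and two balanced multisets of patterns of complete elements of $\mathcal B$, such that:

- **(B1)** The pattern of each $a\in N$ has multiplicity $1$ in $\mu_0$ and $0$ in $\mu_1$.
- **(B2)** If $p$ occurs in $\mu_0$ or $\mu_1$, $i$ is a one-way port of $p$, and $p/i$ is unnamed, then some $p_1$ occurring in $\mu_1$ satisfies $p_1^\circ\trianglelefteq p/i$.

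Its *size* is the number of elements of $\mathcal B$ plus the sum of the finite multiplicities.

### 4.2 From Blueprints to Models

**Lemma 3.** *Every blueprint yields a model $\mathcal J$ of $\mathcal K$ that contains $N$ and whose elements are labelled by patterns, hence by colours, such that:*

*(a) $\mathcal J$ consists of one set of elements with multiplicities $\mu_0$ and of a number, elementary in $s+|N|$, of sets with multiplicities $\mu_1$.*

*(b) For every set $X$ of at most $\ell$ elements, some colour-preserving homomorphism from the restriction of $\mathcal J$ to $X\cup N$ into $\mathcal B$ fixes $N$.*

*Proof.* **Step 1: a tree of bags.** A *bag* for a balanced multiset $\mu$ has $\mu(p)$ elements labelled $p$, for each $p$. Write $p_x$ for the label of $x$. For each unordered pair of classes $E(\alpha,i,\beta,j)$ and $E(\beta,j,\alpha,i)$, choose any bijection between the elements labelled in the first and those labelled in the second. The two classes are disjoint by (P1) and (P3). Set $x\cdot i=y$ and $y\cdot j=x$ for matched elements. This defines all two-way ports.

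Start with a *root bag* for $\mu_0$, and identify each $a\in N$ with the unique element carrying its pattern. Treat each one-way port $i$ of each element $x$ as follows. If $p_x/i$ has name $a$, set $x\cdot i=a$. Otherwise create a child bag for $\mu_1$, and let $x\cdot i$ be an element of it, its *entry*, whose label is given by (B2). Repeating this forever gives a structure $\mathcal U$.

In the structures that we construct, colours, and with them the distinction between one-way and two-way edges, are read from the labels. Every edge satisfies $p_{x\cdot i}^\circ\trianglelefteq p_x/i$. Induction on the radius therefore gives
$$\pi_\ell^{\mathcal U}(x)\trianglelefteq p_x^\circ.\tag{1}$$
The edges between elements of $N$ are the same in $\mathcal U$ and in $\mathcal B$.

**Step 2: local maps.** A *local map on $X$* is a colour-preserving map $h$ on $X\cup N$ that fixes $N$ and satisfies $h(x)\cdot i=h(y)$ whenever $x\cdot i=y$ with $x,y\in X\cup N$. We show that every $X\subseteq\mathcal U\setminus N$ with $|X|\le\ell$ has a local map into $\mathcal B$. Connected components can be treated separately, so let $X$ be connected.

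The one-way edges of $\mathcal U\setminus N$ are bridges leading from a bag to a child. Hence there is a highest bag meeting $X$, and a one-way edge from $N$ into $X$ can only lead to the entry of that bag. If there is such an edge $a\cdot i=x_0$, let $u$ be the element $a\cdot i$ of $\mathcal B$. Otherwise take any $x_0\in X$ in the highest bag, and any $u$ in $\mathcal B$ with pattern $p_{x_0}$. In both cases (1) gives $\pi^{\mathcal U}_\ell(x_0)\trianglelefteq\pi^{\mathcal B}_\ell(u)$.

Take a spanning tree of $X$ rooted at $x_0$. It contains all one-way edges of $X$, and they point away from $x_0$. Following the tree, we can thus write each $x\in X$ as $x_0\cdot w_x$ with $|w_x|<\ell$. Put $h(x)=u\cdot w_x$.

This map preserves colours, tree edges directed away from $x_0$, edges into $N$, and the possible one-way edge from $N$. Since colours record mates, it also preserves the reverses of those among them that are two-way. Any remaining edge $x\cdot i=y$ is two-way and lies inside $X$. The tree path from $x$ to $y$ then stays in one bag, so $h(x)\cdot i$ and $h(y)$ are joined by at most $\ell$ two-way edges. Both have the colour of $y$, so they are equal by (P3).

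**Step 3: folding.** The graph $\mathcal U\setminus N$ has degree at most $d+1$. Give each of its elements an *identifier* in $\{1,\dots,(d+1)^{2\ell+1}\}$, so that distinct elements at distance at most $2\ell$ get distinct identifiers. *Decorate* each element with its colour, its identifier, and the list of its edges to and from $N$. Write $x\equiv_r y$ if the decorated balls of radius $r$ around $x$ and $y$ in $\mathcal U\setminus N$ are isomorphic, by a map that respects ports and sends $x$ to $y$. The number of $\equiv_\ell$-classes is elementary in $s+|N|$.

Keep the root bag, and keep one further bag for each $\equiv_\ell$-class of entries. Redirect each one-way edge that led to an entry to the retained equivalent entry. The result $\mathcal J$ satisfies (a).

Let $X\subseteq\mathcal J\setminus N$ be connected, with $|X|\le\ell$ and $x_0\in X$. We claim that for each $x$ at distance $r$ from $x_0$ in $X$, there is an element $h(x)\equiv_{\ell-r}x$ at distance at most $r$ from $x_0$ in $\mathcal U\setminus N$. Put $h(x_0)=x_0$. To pass from $x$ to a neighbour $y$, we use an isomorphism onto the ball around $h(x)$:

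- If their edge belongs to $\mathcal U$, take the image of $y$.
- If it was redirected to $y$, take the image of its old target, which is equivalent to $y$.
- If it was redirected to $x$, its old target $x'$ is adjacent to $y$ in $\mathcal U$ and satisfies $x'\equiv_{\ell-r}h(x)$. Take the image of $y$ under this last isomorphism.

Now let $x\cdot i=y$ be an edge of $\mathcal J$ inside $X$. As $h(x)\equiv_1x$, the element $h(x)\cdot i$ of $\mathcal U$ has the identifier of $y$. It lies within distance $\ell$ of $x_0$, so it equals $h(y)$. Edges to and from $N$ are preserved because decorations list them. So $h$ is a local map into $\mathcal U$. Composing with Step 2, every set of at most $\ell$ elements of $\mathcal J$ has a local map into $\mathcal B$.

**Step 4: the interpretation.** Interpret atomic concepts at $x$, and roles on the pairs $(x,x)$ and $(x,x\cdot i)$, as the colour of $x$ prescribes. Add all role facts of $\mathcal B$ between elements of $N$. Local maps are then homomorphisms, which proves (b) and the negative role inclusions. The ABox and the positive role inclusions hold by construction.

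Fix $x$, and a complete element $u$ of $\mathcal B$ with pattern $p_x$. They have the same atomic concepts, and either $x=u\in N$ or neither lies in $N$. So the inclusions without roles hold at $x$. By (P1) and the local maps, $x,x\cdot1,\dots,x\cdot d$ are distinct. Thus $x\mapsto u$, $x\cdot i\mapsto u\cdot i$ is a colour-preserving bijection of stars, and the at-least axioms hold at $x$.

Finally, consider an axiom $A\sqsubseteq{\le}n\,R.A'$ with $x$ in $A$, and an $R$-successor $y$ of $x$ in $A'$. Take a local map $h$ on $\{x,y\}$. By (P2), $h(y)$ is in the star of $h(x)$. The role fact was added because $y$ is in the star of $x$, or $x,y\in N$, or $y\cdot j=x$ for some $j$. In the second case $y$ is in the star of $x$, since $h$ fixes both. In the third case $j$ has a mate at $h(y)$, hence at $y$, and again $y$ is in the star of $x$. Applying $h$ shows that the colour of $x$ lists $R$ at the position of $y$. The bijection of stars therefore sends all such $y$ to $R$-successors of $u$ in $A'$, of which there are at most $n$. ∎

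### 4.3 From Models to Blueprints

**Lemma 4.** *Let $\mathcal I$ be a premodel with only complete elements, and let $S\supseteq\mathsf{Ind}$ be a finite set of its elements. There is a blueprint in which $\mathcal B$ is a restriction of $\mathcal I$ and $S\subseteq N$, such that:*

*(a) A pattern has infinite multiplicity only if infinitely many elements of $\mathcal I$ have it.*

*(b) The size of the blueprint is Ackermannian in $|S|$, and so is the number of elements of $\mathcal I$ whose pattern does not occur in $\mu_1$.*

*Proof.* **Step 1: multisets for a given $N$.** Let $N\supseteq S$ be finite, and let $\nu$ be the multiset of the patterns of all elements of $\mathcal I$. The number $P$ of distinct patterns in $\nu$ is elementary in $s+|N|$. Call $p$ *infinite* if $\nu(p)=\infty$.

A balance equation that involves an infinite pattern involves one on each side. It therefore holds in every multiset that gives multiplicity $\infty$ to all infinite patterns. The other equations form a homogeneous linear system in at most $P$ unknowns, with coefficients in $\{0,\pm1\}$. By Pottier [1991], every solution in $\mathbb N$ of such a system is a sum of solutions in $\mathbb N$ of $1$-norm at most $(1+P)^P$.

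Write the finite part of $\nu$ as such a sum. At most $|N|$ summands contain a named pattern, and we let $\mu_0$ be their sum. Let $\mu_1$ be the sum of the other summands, each distinct vector taken once. Give the infinite patterns multiplicity $\infty$ in both. These multisets are balanced and satisfy (B1) and (a). Their finite multiplicities are elementary in $s+|N|$.

Let $N^+$ be the set of elements whose pattern does not occur in $\mu_1$. Then
$$N\subseteq N^+\qquad\text{and}\qquad|N^+|\le|N|(1+P)^P.$$

**Step 2: choosing $N$.** Call $N$ *good* if for every $v\notin N$ there is $v'\notin N^+$ with $\pi_\ell(v')\trianglelefteq\pi_\ell(v)$, where views are taken relative to $N$.

We proceed in rounds numbered from $t_0$, which is fixed below. Put $N_{t_0}=S$. While $N_t$ is not good, choose a counterexample $v_t\notin N_t$ and put $N_{t+1}=N_t^+$.

Let the *shape* of $v$ be $\pi_\ell(v)$ with the names erased. If $t<t'$, then $v_{t'}\notin N_t^+$. So if $v_t$ and $v_{t'}$ have the same shape, there is a word $w$ of length at most $\ell$ with
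$$v_{t'}\cdot w\in N_t\qquad\text{and}\qquad v_{t'}\cdot w\ne v_t\cdot w.\tag{2}$$

We insert the rounds, in order, into a forest with one root per shape. If the shape of $v_{t'}$ is new, then $t'$ becomes a root. Otherwise we start at the root for that shape. At a node $t$, we choose $w$ as in (2) and follow the edge labelled $(w,v_{t'}\cdot w)$. If there is no such edge, we create it and place $t'$ at its end.

If an edge labelled $(w,a)$ leaves $t$, then $v_t\cdot w\neq a$, while $v_{t'}\cdot w=a$ for every node $t'$ below that edge. Hence no word occurs twice along a branch. The forest thus has depth at most $D$, the number of words of length at most $\ell$. There is one *place* at depth $0$ for each possible shape, and each node $t$ creates $D|N_t|$ places for children.

Each round increases $s+|N_t|$ by at most a fixed elementary function. We can therefore choose $t_0$, elementary in $s+|S|$, so that $|N_t|$ and the number of places existing at the start of round $t$ are both less than $F_4(t)$.

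We claim that if rounds $t,\dots,t'-1$ all add nodes of depth greater than $D-j$, then $t'<F_{4+2j}(t)$. For $j=0$ we have $t'=t$. Assume the claim for $j$, put $r=4+2j$, and suppose that all the depths are at least $D-j$. These rounds create no place at depth $D-j$, so fewer than $F_4(t)$ of them use that depth. They cut the sequence into at most $F_4(t)$ runs to which the claim for $j$ applies. Hence
$$t'<F_r^{F_4(t)}(t)\le F_{r+1}(F_r(t))\le F_{r+2}(t).$$
Taking $j=D+1$, we reach a good set $N$ before round $F_{2D+6}(t_0)$. Its size is Ackermannian in $|S|$.

**Step 3: the finite premodel.** For this $N$, choose in $\mathcal I$ one representative $u$ of each pattern occurring in $\mu_0$ or $\mu_1$. Restrict $\mathcal I$ to the elements $u\cdot w$ with $|w|\le\ell+2$. The representatives remain complete and keep their patterns. Goodness gives (B2), and the bounds of Step 1 give (b). ∎

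### 4.4 The Decision Procedure

*Proof of Theorem 2.* Suppose that $q^{\mathcal I}<m$. Mark exactly the elements occurring in c-matches, and apply Lemma 4 with $S$ consisting of these elements and $\mathsf{Ind}$. Since $|S|\le|\mathsf{Ind}|+m\ell$, we obtain a blueprint of size Ackermannian in $|\mathcal A|+m$. In it, $q^{\mathcal B}<m$ and all marked elements lie in $N$. If $\mathcal I$ is finite, so are all multiplicities.

Conversely, take a blueprint with these properties and the model $\mathcal J$ of Lemma 3. Let $\sigma$ be a match in $\mathcal J$, and let $h$ be given by Lemma 3(b) for its image. Then $h\circ\sigma$ is a match in $\mathcal B$. By (P4), $\sigma(z)$ is marked for each counting variable $z$. Its pattern is therefore named, so $\sigma(z)\in N$ and $h(\sigma(z))=\sigma(z)$. Thus $q^{\mathcal J}\le q^{\mathcal B}<m$. If the multiplicities are finite, Lemma 3(a) bounds the size of $\mathcal J$.

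It suffices to enumerate the blueprints up to the size bound, which takes time elementary in that bound. ∎

*Proof of the upper bounds in Theorem 1.* Theorem 2 handles the lower end $m$. It also decides (finite) satisfiability: take $m=1$ and the query $\exists z\,A(z)$ with $A$ fresh.

For a finite upper end $M$, consider all ways of adding to $\mathcal A$ a set of $M+1$ instances of $q$ that differ pairwise on the counting variables, using $\mathsf{Ind}$ and at most $(M+1)\ell$ fresh individuals. Some (finite) model has more than $M$ c-matches if and only if one of the resulting KBs is (finitely) satisfiable. ∎

## 5 Rooted and Exhaustive Counting CQs

A query can forbid two elements from being equal, but it cannot directly require them to be equal. Our lower bounds work around this by building a test for inequality, one element at a time. As in Tobies [2000] and Glimm et al. [2011], elements are made unique by counters along an inverse-functional chain. Here, however, the counter values are themselves elements of the chain.

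### 5.1 Specifications

**Definition 4.** A *specification* consists of finitely many of each of the following:

- unary function symbols, including $\mathsf{pred}$, and unary predicates, including $\mathsf{Num}$ and $\mathsf{Base}$;
- *facts* $f(a)=b$, $U(a)$ and $\neg U(a)$ about constants, which are consistent and decide $\mathsf{Num}(a)$ for every constant $a$;
- *constraints* $\neg\exists\mathbf x\,\varphi$, where $\varphi$ is a connected conjunction of formulas $f(x)=y$, $U(x)$ and $\neg U(x)$ over variables, and mentions at least one predicate.

A *solution* is a structure with total functions that satisfies the facts and constraints, in which the constants are distinct, $\mathsf{pred}$ is injective, and $\mathsf{Base}$ holds only where a fact asserts it.

The next lemma uses products of counts and a dummy element that matches every subquery, following Kostylev and Reutter [2015] and Bienvenu et al. [2020].

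**Lemma 5.** *From a specification one can compute in polynomial time a DL-Lite$_{\mathcal F}$ KB, a CCQ $q$ and a number $m$ such that a (finite) solution exists if and only if some (finite) model has at most $m$ c-matches. The TBox and the query do not depend on the constants or facts. The query can be chosen exhaustive, or alternatively rooted.*

*Proof.* We use a role $R_f$ for each function and a role $R_U$ for each predicate. The TBox is
$$D\sqsubseteq\exists R_f,\quad\exists R_f^-\sqsubseteq D,\quad D\sqsubseteq\exists R_U,\quad\exists R_U^-\sqsubseteq\mathsf{Val},\quad\mathsf{funct}(R_{\mathsf{pred}}^-).$$
We translate $f(x)=y$, $U(x)$ and $\neg U(x)$ as $R_f(x,y)$, $R_U(x,\mathsf{tt})$ and $R_U(x,\mathsf{ff})$. The ABox contains the translated facts and $D(a)$ for each constant. For a dummy individual $o$, it also contains all assertions $R_f(o,o)$, $R_U(o,\mathsf{tt})$ and $R_U(o,\mathsf{ff})$.

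Consider the following subqueries, in which all variables are counted except $y$ and $y'$ in (v).

| | Subquery | c-matches present in every model |
|---|---|---|
| (i) | $R_f(z,o)$, for each $f$ | $1$ |
| (ii) | $R_{\mathsf{Base}}(z,\mathsf{tt})$ | $1+{}$the number of facts $\mathsf{Base}(a)$ |
| (iii) | the translation of $\varphi$, for each constraint | $1$ (all variables sent to $o$) |
| (iv) | $\mathsf{Val}(z)$ | $2$ |
| (v) | $R_{\mathsf{Num}}(y,b)\wedge R_U(y,z)$ and $R_{\mathsf{Num}}(y,b)\wedge R_f(y,y')\wedge R_{\mathsf{Num}}(y',z)$, for all $U$, $f$ and $b\in\{\mathsf{tt},\mathsf{ff}\}$ | $2$ each |

The exhaustive query is the conjunction of (i)–(iv) on disjoint variables. The rooted query uses (v) in place of (iv). Let $m$ be the product of the listed numbers. Counts multiply, so $q^{\mathcal I}\le m$ holds exactly when no subquery has an additional c-match.

Given a solution, add $o$, $\mathsf{tt}$ and $\mathsf{ff}$ to its translation, together with the assertions about $o$. Let $D$ hold of $o$ and of the elements of the solution, and let $\mathsf{Val}=\{\mathsf{tt},\mathsf{ff}\}$. This model has no additional c-match. In particular, a match of (iii) either sends all variables to $o$ or, by connectedness, violates a constraint.

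Conversely, take a model with no additional c-match. Let $\Delta$ be the set of elements of $D$, other than $o$, with an $R_{\mathsf{Num}}$-edge to $\mathsf{tt}$ or $\mathsf{ff}$. It contains the constants. By (i) and either (iv) or (v), every $R_f$-successor of an element of $\Delta$ is in $\Delta$, and every $R_U$-successor is $\mathsf{tt}$ or $\mathsf{ff}$. Choose one successor for each element and role, following the facts where they apply. In the resulting structure on $\Delta$, $\mathsf{pred}$ is injective by functionality, $\mathsf{Base}$ is as required by (ii), and the constraints hold by (iii). ∎

Subquery (ii) closes a set that is defined by a query. This differs from closing predicates of DL-Lite$_{\mathcal F}$, for which Franconi et al. [2011] report coNP data complexity.

### 5.2 Building a Grid

We write constraints as universal sentences in which equalities and existential quantifiers occur only negatively. To obtain the form of Definition 4, negate the sentence, pass to disjunctive normal form, name the subterms, and identify equated variables. In all sentences below, the resulting conjunctions are connected.

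The variables $x,y$ range over *numbers* (predicate $\mathsf{Num}$), and $z$ ranges over *cells* (predicate $\mathsf{Cell}$). Constraints impose the types
$$\mathsf{pred}:\mathsf{Num}\to\mathsf{Num},\quad\mathsf{start}:\mathsf{Num}\to\mathsf{Cell},\quad\mathsf{right}:\mathsf{Cell}\to\mathsf{Cell},\quad X,Y:\mathsf{Cell}\to\mathsf{Num}.$$
The constants asserted to be in $\mathsf{Base}$ are numbers $e_0,\dots,e_n$. We include the fact $\mathsf{First}(e_0)$ and, for $1\le a\le n$, the facts $\neg\mathsf{First}(e_a)$ and $\mathsf{pred}(e_a)=e_{a-1}$.

The construction has two parameters: an atom $\mathsf{Row}(y,z)$, and an existential formula $x\prec y$ in which only unary predicates may be negated. We abbreviate
$$x<y\ :=\ \exists z\,(\mathsf{Row}(y,z)\wedge\mathsf{Lt}(z)\wedge X(z)=x),\qquad x\approx y\ :=\ \neg(x\prec y)\wedge\neg(y\prec x),$$
and impose:

- **(G1)** $\mathsf{First}(x)\to\mathsf{Base}(x)$.
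- **(G2)** $\mathsf{First}(X(\mathsf{start}(y)))$ and $Y(\mathsf{start}(y))\approx y$.
- **(G3)** $\mathsf{pred}(X(\mathsf{right}(z)))\approx X(z)$ and $Y(\mathsf{right}(z))\approx Y(z)$.
- **(G4)** $\mathsf{Row}(y,z)\wedge X(z)\prec y\to\mathsf{Lt}(z)$.

In a solution, $\mathsf{First}$ holds of no number but $e_0$. Extend $e_0,\dots,e_n$ by letting $e_{t+1}$ be the number with $\mathsf{pred}(e_{t+1})=e_t$, as long as it exists and differs from $e_0$. By injectivity, the $e_t$ are well defined and pairwise distinct.

Call $e_t$ *separated* if $e_t\prec y$ for every number $y\notin\{e_0,\dots,e_t\}$. If $e_0,\dots,e_t$ are separated and $a\le t$, then $y\approx e_a$ implies $y=e_a$.

**Lemma 6.** *Suppose that $e_0,\dots,e_t$ exist and are separated. Let $y$ be a number and $z_a=\mathsf{right}^a(\mathsf{start}(y))$. Then $X(z_a)=e_a$ for $a\le t$, and $\mathsf{pred}(X(z_{t+1}))=e_t$. If $y\in\{e_0,\dots,e_t\}$, then also $Y(z_a)=y$ for all $a$.*

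*Proof.* We use induction on $a$, starting from (G2). If $X(z_a)=e_a$ with $a\le t$, then (G3) gives $\mathsf{pred}(X(z_{a+1}))=e_a$. For $a<t$, injectivity yields $X(z_{a+1})=e_{a+1}$. The claim about $Y$ follows from the second halves of (G2) and (G3). ∎

Now fix a deterministic one-tape Turing machine $\mathcal M$ and an input $w$ that fits in positions $1,\dots,n$. The head starts at position $1$ and never visits the blank position $0$. Configurations are words over an alphabet $\Gamma$ with blank $\square$, and halting configurations repeat. A local rule $\delta:\Gamma^3\to\Gamma$ determines each symbol from the three nearest symbols of the previous configuration.

For $a\le n$ we add the fact $\mathsf{In}_\gamma(e_a)$, where $\gamma$ is the initial symbol at position $a$. We impose:

- **(M1)** $\mathsf{First}(X(z))\to\mathsf{Sym}_\square(z)$.
- **(M2)** If $\mathsf{First}(Y(z))$, then $\mathsf{In}_\gamma(X(z))\to\mathsf{Sym}_\gamma(z)$ and $\neg\mathsf{Base}(X(z))\to\mathsf{Sym}_\square(z)$.
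- **(M3)** Suppose that neither $X(z)$ nor $Y(z)$ is in $\mathsf{First}$. Suppose that cells $z_1,z_2,z_3$ satisfy $\mathsf{Sym}_{\gamma_i}(z_i)$ and $Y(z_i)=\mathsf{pred}(Y(z))$, with $X(z_1)=\mathsf{pred}(X(z))$ and $X(z_2)=X(z)=\mathsf{pred}(X(z_3))$. Then $\mathsf{Sym}_{\delta(\gamma_1,\gamma_2,\gamma_3)}(z)$.
- **(M4)** $\neg\mathsf{Sym}_\gamma(z)$ whenever $\gamma$ contains the accepting state.

**Lemma 7.** *Consider a solution in which all $e_t$ are separated. Suppose that the sequence $(e_t)$ is infinite, or that it ends at $e_L=\mathsf{pred}(e_0)$ and $\mathcal M$ halts on $w$ in fewer than $L$ steps. Then $\mathcal M$ does not accept $w$.*

*Proof.* By Lemma 6, each pair $(e_a,e_t)$ is the pair of coordinates of some cell. By (M1)–(M3) and induction on $t$, every such cell carries the symbol at position $a$ at time $t$. In the finite case, position $L+1$ stays blank, so column $0$ correctly stands in for it. Now (M4) applies. ∎

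### 5.3 A Grid of Ackermannian Size

Fix $k$ and $n\ge2$. We define vectors $v(t)=(v_0(t),\dots,v_k(t))$, starting with $v(0)=(n,0,\dots,0)$. If $v(t)\ne0$, we obtain $v(t+1)$ by decrementing the last nonzero coordinate $j$ and, if $j<k$, setting coordinate $j+1$ to $t$. The sequence decreases lexicographically, so it reaches $0$ at some time $L$.

Suppose that the last nonzero coordinate at time $t$ is $k-i$. Then it has dropped by one, with all later coordinates zero, at time $G_i(t)$, where
$$G_0(t)=t+1,\qquad G_{i+1}(t)=G_i^t(t+1).$$
By induction, $G_i(t)\ge F_i(t)$ and $G_i(t)>t$. As $L=G_k^n(0)$, we get
$$L\ge n\qquad\text{and}\qquad L>F_k(n-2).\tag{3}$$

We add functions $c_0,\dots,c_k:\mathsf{Num}\to\mathsf{Num}$ and let $\mathsf{Row}(y,z)$ be $Y(z)=y$. For $0\le j\le k+1$, put
$$x=_jy\ :=\ \bigwedge_{i<j}c_i(x)=c_i(y),\qquad x\prec_jy\ :=\ \bigvee_{i<j}\big(x=_iy\ \wedge\ c_i(y)<c_i(x)\big).$$
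Let $x\preceq_jy$ be the disjunction of these two formulas, and let $\prec$ be $\prec_{k+1}$. We impose:

- **(C1)** $x\preceq_jc_j(x)\to\mathsf{Base}(c_j(x))$, for $0\le j\le k$.
- **(C2)** $x\preceq_{k+1}\mathsf{pred}(x)\to\mathsf{First}(x)$.
- **(C3)** $\mathsf{First}(x)\leftrightarrow\bigwedge_j\mathsf{First}(c_j(\mathsf{pred}(x)))$.
- **(C4)** Let $y=\mathsf{pred}(x)$. If $j$ is the largest index with $\neg\mathsf{First}(c_j(y))$, then $c_j(x)\approx\mathsf{pred}(c_j(y))$, $c_{j+1}(x)\approx y$ if $j<k$, and $c_i(x)\approx c_i(y)$ for all other $i$.

We add the facts $c_0(e_0)=e_n$ and $c_j(e_0)=e_0$ for $j\ge1$. For all $a<b\le n$, we add a constant asserted to be in $\mathsf{Cell}$ and $\mathsf{Lt}$ but not in $\mathsf{Num}$, with coordinates $(e_a,e_b)$.

**Lemma 8.** *In every solution, the numbers are exactly $e_0,\dots,e_L$, they are all separated, and $\mathsf{pred}(e_0)=e_L$.*

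*Proof.* Let $t\ge0$. Suppose that $e_0,\dots,e_{t-1}$ exist and are separated, and that the set $W$ of all other numbers is nonempty. We show that $e_t$ exists and is separated.

Put $r=\max(n,t-1)$. We have $e_a<e_b$ whenever $a<b\le r$. This follows from the facts if $b\le n$, and from Lemma 6 and (G4) otherwise.

We construct nonempty sets $W=W_0\supseteq\dots\supseteq W_{k+1}$ such that each $x\in W_j$ satisfies
$$x=_jy\ \text{ for all }y\in W_j,\qquad x\prec_jy\ \text{ for all }y\in W\setminus W_j.$$
This is trivial for $j=0$. Let $j\le k$ and $x\in W_j$. If $c_j(x)\in W$, then $x\preceq_jc_j(x)$, so $c_j(x)$ is in $\mathsf{Base}$ by (C1). In all cases, therefore, $c_j(x)\in\{e_0,\dots,e_r\}$. Let $W_{j+1}$ consist of those $x\in W_j$ for which the index of $c_j(x)$ is largest. The required property follows from the previous paragraph.

Take $x\in W_{k+1}$. If $\mathsf{pred}(x)\in W$, then (C2) gives $x=e_0$, and so $t=0$. Otherwise $\mathsf{pred}(x)=e_a$ with $a<t$, so $x=e_{a+1}$, and $x\in W$ forces $a+1=t$. Hence $W_{k+1}=\{e_t\}$, and $e_t$ is separated.

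Thus all $e_t$ are separated, and their sequence exhausts the numbers if it is finite. In particular, $\approx$ in (C4) forces equality along the sequence. By induction, $c_j(e_t)=e_{v_j(t)}$ whenever $t\le L$ and $e_t$ exists. By (C3), there is no $e_{L+1}$. So $\mathsf{pred}(e_0)$ is some $e_t$ with $t\le L$, and (C3) gives $v(t)=0$, that is, $t=L$. ∎

**Lemma 9.** *If $\mathcal M$ halts on $w$ in fewer than $L$ steps without accepting, then there is a finite solution.*

*Proof.* Take the numbers $0,\dots,L$, with $e_a=a$, $\mathsf{First}=\{0\}$ and $\mathsf{pred}$ cyclic. The cells are the pairs of numbers, with projections $X$ and $Y$. Put $\mathsf{start}(y)=(0,y)$ and $\mathsf{right}(a,y)=(a+1\bmod(L+1),y)$. Let $\mathsf{Lt}$ hold of $(a,b)$ when $a$ is smaller than $b$, and let $c_j(t)=v_j(t)$. Functions are the identity outside their declared domains. The predicates $\mathsf{Base}$ and $\mathsf{In}_\gamma$ follow the facts, and $\mathsf{Sym}_\gamma$ follows the computation.

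Both $<$ and $\prec$ are then the usual order, and $\approx$ is equality. All constraints except (C1) follow directly from the definitions.

For (C1), the value $v_j(t)$ is in $\mathsf{Base}$ if $j=0$ or $v_j(t)=0$. Otherwise, coordinate $j$ was last set in a step from some time $t'$ to $t'+1\le t$, and $v_j(t)\le t'$. That step decreased coordinate $j-1$. So the first $j$ coordinates are lexicographically larger at time $v_j(t)$ than at time $t$, and the premise of (C1) is false. ∎

*Proof of the lower bounds in Theorem 1.* Suppose that $\mathcal M$ halts on $w$ within $F_k(n-2)$ steps. By (3) and Lemmas 7–9, there is no solution if $\mathcal M$ accepts, and there is a finite solution otherwise. By Lemma 5, $\mathcal M$ accepts $w$ if and only if $[m+1,\infty]$ is certain, under either semantics.

For a language in $\mathsf{Ack}$, suitable values of $k$ and $n$ are primitive recursive in $w$. For a primitive recursive language, we can fix $k$ and let $n$ be $|w|$ plus a constant. Then only the constants and facts depend on $w$, and they are computable in polynomial time. ∎

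## 6 Transitive Roles and Plain CQs

With a transitive role, a query can reach the whole row of a number directly. The counters then become unnecessary, and the grid can be infinite.

**Theorem 10.** *CCQ answering is undecidable for a fixed CCQ and a fixed TBox consisting of DL-Lite$_{\mathcal F}$ axioms, one transitivity axiom and two role inclusions. The functional role occurs in none of these three axioms. The CCQ can be chosen exhaustive or rooted.*

*Proof.* We extend specifications by a binary symbol $\mathsf{Reach}$, whose atoms may occur unnegated in the conjunctions $\varphi$. A solution must interpret it as a transitive relation containing the graphs of $\mathsf{start}$ and $\mathsf{right}$. Lemma 5 holds with the same proof once we add $R_{\mathsf{start}}\sqsubseteq\mathsf{Reach}$, $R_{\mathsf{right}}\sqsubseteq\mathsf{Reach}$ and the transitivity of $\mathsf{Reach}$ to the TBox.

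We use the specification of Section 5.2 with
$$\mathsf{Row}(y,z):=\mathsf{Reach}(y,z),\qquad x\prec y\ :=\ \neg\mathsf{First}(y)\wedge\big(\mathsf{First}(x)\vee\mathsf{pred}(x)<\mathsf{pred}(y)\big),$$
and with the two further constraints
$$\mathsf{First}(x)\to\mathsf{Pos}(x),\qquad\mathsf{Pos}(\mathsf{pred}(x))\to\mathsf{Pos}(x)\wedge\neg\mathsf{First}(x).$$

In any solution, $e_0$ is separated. Suppose that $e_0,\dots,e_t$ exist and are separated. By Lemma 6, some number has predecessor $e_t$. It differs from $e_0$ because $e_t$ is in $\mathsf{Pos}$. So $e_{t+1}$ exists.

Let $y\notin\{e_0,\dots,e_{t+1}\}$ be a number. By injectivity, $y'=\mathsf{pred}(y)$ is not among $e_0,\dots,e_t$. The cell $z=\mathsf{right}^t(\mathsf{start}(y'))$ satisfies $\mathsf{Reach}(y',z)$ and, by Lemma 6, $X(z)=e_t\prec y'$. So (G4) gives $\mathsf{Lt}(z)$. Hence $e_t<y'$, and so $e_{t+1}\prec y$. By induction, the sequence $(e_t)$ is infinite and separated. By Lemma 7, $\mathcal M$ does not accept $w$.

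Conversely, suppose that $\mathcal M$ does not accept $w$. Take the structure of Lemma 9 without the counters and with $\mathbb Z$ as the set of numbers, where $\mathsf{pred}(a)=a-1$ and $\mathsf{right}(a,y)=(a+1,y)$. Define $\mathsf{Lt}$ from the order $0,1,2,\dots,-2,-1$, in which the negative numbers come last. Let $\mathsf{Pos}=\mathbb N$, and let $\mathsf{Reach}$ be the equivalence relation with classes $\{y\}\cup(\mathbb Z\times\{y\})$. Cells with a negative coordinate are blank. Both $<$ and $\prec$ coincide with the chosen order, and all constraints hold.

It remains to fix a machine $\mathcal M$ whose language is undecidable. ∎

**Theorem 11.** *CQ entailment and finite CQ entailment are $\mathsf{Ack}$-complete for every logic between $\mathcal{ALCOIF}$ and $\mathcal{ALCHOIQ}$. CQ entailment is undecidable for $\mathcal{SHOIF}$.*

*Proof.* The upper bounds are special cases of Theorem 2. For the lower bounds, take a specification with forbidden conjunctions $\varphi_1,\dots,\varphi_r$ on disjoint variables, and choose a variable $x_j$ in each. This time we translate $U(x)$ and $\neg U(x)$ by atomic concepts $U$ and $\bar U$. The TBox is
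$$D\sqsubseteq\exists R_f.D,\qquad\mathsf{funct}(R_{\mathsf{pred}}^-),\qquad D\sqcap\bar U\equiv D\sqcap\neg U,$$
$$D\sqcap\mathsf{Base}\sqsubseteq\{e_0\}\sqcup\dots\sqcup\{e_n\},\qquad D\sqsubseteq\exists S_j^-.C_j\quad(1\le j\le r),$$
where $C_j$ is the conjunction of the concepts $\exists S_i.\{o\}$ for $i\neq j$. The ABox contains the facts, $D(a)$ for each constant, and all assertions $R_f(o,o)$, $U(o)$ and $\bar U(o)$. The CQ is the existential closure of $\bigwedge_j(S_j(y,x_j)\wedge\varphi_j)$.

Given a model with no match, choose successors inside $D$ as in Lemma 5. A match of $\varphi_j$ in the resulting structure would extend to a match of the CQ, by the last axiom and by sending the variables of the other $\varphi_i$ to $o$. So this structure is a solution.

Given a solution, let $D$ be its domain and add $o$. For each element $u$ of $D$ and each $j$, add a fresh element with an $S_j$-edge to $u$ and $S_i$-edges to $o$ for $i\ne j$. A match of the CQ in this model would send some $x_j$ into the solution, and with it all of $\varphi_j$, which is impossible.

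Both directions preserve finiteness, so Section 5.3 gives $\mathsf{Ack}$-hardness. Adding the three axioms for $\mathsf{Reach}$ and using the specification of Theorem 10 gives undecidability. ∎

Unique names can be axiomatized with disjoint concepts. The undecidability result therefore also applies to $\mathcal{SHOIN}$ and $\mathcal{SROIQ}$, the logics of OWL DL and OWL 2 DL, when transitive roles may occur in queries.

## 7 Best Certain Answers

The best certain interval of a satisfiable KB is $[\min_{\mathcal I}q^{\mathcal I},\sup_{\mathcal I}q^{\mathcal I}]$. Either end may be infinite, so testing candidate intervals one after another does not suffice to find it.

**Theorem 12.** *For $\mathcal{ALCHOIQ}$, the best certain interval is computable in time Ackermannian in $|\mathcal A|$, over arbitrary and over finite models.*

*Proof.* We show that each end is either infinite or Ackermannian in $|\mathcal A|$. The tests of Section 4.4 then determine it.

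*Lower end.* Let $q^{\mathcal I}$ be finite. Mark exactly the elements occurring in c-matches, and apply Lemma 4 with $S=\mathsf{Ind}$. The patterns of marked elements get finite multiplicities. By Lemma 3(a), the number $b$ of marked elements of $\mathcal J$ is Ackermannian in $|\mathcal A|$. By Lemma 3(b) and (P4), $q^{\mathcal J}\le(b+1)^\ell$. Moreover, $\mathcal J$ is finite if $\mathcal I$ is.

*Upper end.* Let $b$ be the bound of Lemma 4(b) for sets of size at most $|\mathsf{Ind}|+\ell$, and put $r=b+\ell^\ell+1$. Suppose that $q^{\mathcal I}>\ell^\ell\,\ell!\,r^\ell$. We show that the count is unbounded.

Choose one match for each c-match. Each set is the image of at most $\ell^\ell$ matches. By the sunflower lemma [Erdős and Rado, 1960], any family of more than $\ell!\,r^\ell$ sets of size at most $\ell$ has $r$ members whose pairwise intersections all equal one set $K$. We thus obtain $r$ matches whose images are disjoint outside $K$. Discard those, at most $\ell^\ell$, that send all counting variables into $K$. Call the parts of the remaining images outside $K$ the *petals*.

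Make $\mathcal I$ a premodel with all elements marked. Use the $\ell$ spare ports so that the star of each petal element contains the whole image of its match. Apply Lemma 4 with $S=\mathsf{Ind}\cup K$. There are more than $b$ petals, so all patterns of some petal $Z$ occur in $\mu_1$. The edges inside $Z$ are two-way, so these patterns are distinct by (P3).

For any $n\ge1$, replacing $\mu_0$ by $\mu_0+n\mu_1$ gives another blueprint. Its root bag contains $n$ disjoint sets labelled like $Z$. The bijections in Step 1 of Lemma 3 are arbitrary, so we may choose them to reproduce the edges inside $Z$ on each of these sets. The edges from $Z$ to $K$ are reproduced because the patterns name their targets, and the facts inside $K$ are kept. Each of the $n$ sets therefore gives a different c-match, and $q^{\mathcal J}\ge n$. Again $\mathcal J$ is finite if $\mathcal I$ is. ∎

## 8 Conclusion & Future Work

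CCQ answering remains decidable when functional roles, number restrictions and nominals are added. A single functionality axiom, however, raises its combined complexity to $\mathsf{Ack}$ and makes its data complexity non-elementary. In DL-Lite$_{\mathcal F}$, this happens as soon as either rootedness or exhaustiveness is dropped from the known tractable case.

Our lower bounds use cyclic queries, and it would be useful to know the exact complexity for acyclic CCQs. The undecidability proof uses role inclusions, so it does not settle CQ entailment for $\mathcal{SHOIF}$ without them.
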